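\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\Od}{\mathcal{O}}
\newcommand{\Fu}{\mathcal{F}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Lens rigidity is not generic in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Lens rigidity, conjugacy rigidity, trapped geodesics, conjugate points}

\begin{abstract}
We show that every compact surface with boundary carries a nonempty $C^2$-open set of metrics with strictly convex boundary, none of which is lens rigid. We also show that every metric of positive curvature on $S^2$ has nontrivial deformations with smoothly conjugate geodesic flows, and that the geodesic flow of every nearby reversible Finsler metric is conjugate to a Riemannian one. One consequence is that there are spheres of positive curvature whose geodesic flow has positive Liouville entropy.
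\end{abstract}

\maketitle

\section{Introduction}

This paper is about surfaces that cannot be recovered from their geodesics. Unless we say otherwise, surfaces are compact and connected and all objects are $C^\infty$.

Let $(M,g)$ be a surface with boundary. The geodesic determined by an inward unit vector at $\partial M$ either returns to $\partial M$ or is trapped. The \emph{lens data} record, for each such vector, the travel time and (when it is finite) the exit vector. We say $(M,g)$ is \emph{lens rigid} if every surface with the same boundary and the same lens data is isometric to it by a map fixing the boundary. For a closed surface the parallel question is whether $g$ is determined by its geodesic flow up to smooth, time preserving conjugacy.

Both kinds of rigidity are known to fail in some examples, but the examples we know of are built from surfaces of revolution or Zoll surfaces. It is natural to hope that they are accidents of symmetry and that a generic metric is rigid. We will see that this is false.

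Let $\Omega$ be an orientable subsurface of the interior of $M$, and let $\Omega^\circ$ be its interior. We call $\Omega$ \emph{focusing} if
\begin{enumerate}
\item $\partial\Omega$ is either empty or strictly concave, and
\item every maximal geodesic of $\Omega^\circ$ contains a pair of conjugate points.
\end{enumerate}
Strictly concave means that the Hessian of the inward distance to $\partial\Omega$ is positive on $T\partial\Omega$. A sphere of positive curvature is focusing. So is what remains of a round sphere after removing a cap smaller than a hemisphere. The condition is open in the $C^2$ topology.

\begin{thm}\label{lens}
Let $(M,g)$ be a surface with boundary that contains a focusing domain. For every $m$ there is a smooth family of metrics $g_\tau=e^{2\varphi_\tau}g$, defined for $\tau$ near $0$ in $\R^m$ and with $g_0=g$, which all have the same lens data. No two of them are isometric by a map fixing $\partial M$.

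In every conformal class on every surface with boundary there is a metric with a $C^2$-neighborhood in which all metrics have strictly convex boundary and contain a focusing domain.
\end{thm}

\begin{thm}\label{closed}
Let $g$ be a metric of positive curvature on $S^2$, or more generally any metric on a closed surface that contains a focusing domain. For every $m$ there is a smooth family $g_\tau=e^{2\varphi_\tau}g$, defined for $\tau$ near $0$ in $\R^m$ and with $g_0=g$, whose geodesic flows are all smoothly conjugate. The parameters belonging to any one isometry class form a set of Hausdorff dimension at most $6$.
\end{thm}

In particular every sphere of positive curvature has nontrivial deformations that preserve the length spectrum.

Behind both theorems is the fact that, over a focusing domain, being Riemannian puts no local restriction on a reversible Reeb flow. Let $\pi:SM\to M$ be the unit tangent bundle of $g$, let $\alpha$ be its Liouville form, and let $\iota(v)=-v$. After rescaling the fibers, the geodesic flow of $e^{2\varphi}g$ is the Reeb flow of $e^\varphi\alpha$.

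\begin{thm}\label{realize}
Let $\Omega$ be a focusing domain in $(M,g)$. Let $\beta$ be a $1$-form on $SM$ with $\iota^*\beta=-\beta$ that agrees with $\alpha$ outside $\pi^{-1}(\Omega)$. If $\beta$ is sufficiently close to $\alpha$ in the $C^\infty$ topology, then
$$\beta=\psi^*(e^\varphi\alpha)$$
for a function $\varphi$ on $M$ supported in $\Omega$ and a diffeomorphism $\psi$ of $SM$ that commutes with $\iota$ and is the identity outside $\pi^{-1}(\Omega^\circ)$. The pair $(\psi,\varphi)$ depends smoothly on $\beta$ and is $(\mathrm{id},0)$ when $\beta=\alpha$.
\end{thm}

For example, $\beta$ could be the Hilbert form of a reversible Finsler metric. Perturbing a contact form is far easier than perturbing a Riemannian metric, since it can be done locally in $SM$. Theorem \ref{realize} turns perturbations of the first kind into perturbations of the second. Here are two applications.

\begin{cor}\label{entropy}
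There are metrics on $S^2$, arbitrarily $C^\infty$-close to the round one, whose geodesic flows have positive entropy with respect to Liouville measure.
\end{cor}

\begin{cor}\label{closing}
Let $g$ have positive curvature on $S^2$ and let $O$ be a nonempty open set of unit vectors. There are arbitrarily $C^\infty$-small $\varphi$ for which $e^{2\varphi}g$ has a closed geodesic tangent to a vector of $O$.
\end{cor}

\bigskip

We now describe earlier work. Simple surfaces are lens rigid by Pestov and Uhlmann \cite{PU}. Croke and Herreros \cite{CH} proved lens rigidity in the presence of trapped geodesics for the flat cylinder, the flat M\"obius strip and negatively curved cylinders with convex boundary. There is by now a substantial theory when there are no conjugate points and the trapped set is hyperbolic; see \cite{Gu,GM,CGL}. Stefanov and Uhlmann \cite{SU} proved a local result for generic metrics, assuming that enough geodesics are free of conjugate points. Alexakis and Lassas \cite{AL} recover a surface with strictly convex boundary as far as the outermost trapped geodesics. Theorem \ref{lens} shows that one cannot hope to recover the whole surface, even for generic metrics.

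The standard counterexamples come from sliding a bump along a cylinder \cite{Cr} and from the constructions of Croke and Kleiner \cite{CK}. For the round sphere, the deformations in Theorem \ref{closed} are Zoll metrics. Their existence is due to Zoll and, in the generality found here, to Guillemin \cite{Gn}, who used the Nash--Moser theorem; see also \cite{LM,AMN}. Abbondandolo and Mazzucchelli \cite{AM} study isospectral spheres of revolution with one equator. In all these cases the geodesic flow is integrable on the part of the surface being deformed. We make no assumption on the dynamics.

Metrics on $S^2$ with positive Liouville entropy were found by Donnay \cite{Do} and by Burns and Gerber \cite{BG}. They have regions of negative curvature. In positive curvature, Knieper and Weiss \cite{KW} obtained positive topological entropy, and as far as we know the question for Liouville entropy was open. Our proof of Corollary \ref{entropy} rests on a theorem of Berger and Turaev \cite{BT}, and follows Burago and Ivanov's use of perturbed return maps in the Finsler setting \cite{BI}. Corollary \ref{closing} rests on Irie's closing lemma for Reeb flows \cite{Ir}. For Riemannian metrics Irie's method prescribes the approximate position of the closed geodesic but not its direction, while Rifford's \cite{Ri} prescribes both in the $C^1$ topology.

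\bigskip

The main work is to solve the linearized equation
\begin{equation}\label{linear}
Xu+f=h,
\end{equation}
where $X$ generates the geodesic flow, $h$ is a given even function on $SM$, and the unknown $f$ must be a function on $M$. A singularity of $h$ travels along a geodesic, and its vertical frequency evolves as a Jacobi field. When this field changes sign, the singularity can be absorbed into $f$. Two known ideas enter here. One is that singularities of the geodesic ray transform cancel at conjugate points, due to Monard, Stefanov and Uhlmann \cite{MSU}. The other is the commutator formula for the fiberwise Hilbert transform from \cite{PU}. The overall scheme, a parametrix followed by a uniqueness argument, is familiar from control theory \cite{BLR}.

Section \ref{focusing} collects the geometry that we need. We solve (\ref{linear}) in Section \ref{linearcase} and prove Theorem \ref{realize} in Section \ref{nonlinearcase}. Theorems \ref{lens} and \ref{closed} are proved in Section \ref{deformations}, and the corollaries in Section \ref{positive}.

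\section{Focusing domains}\label{focusing}

Everything we construct is supported over $\Omega$. So until Section \ref{deformations} we replace $M$ by a closed oriented Riemannian surface $N$ containing a neighborhood of $\Omega$. Write $\Sigma=SN$.

When $\partial\Omega\neq\emptyset$, fix a smooth function $\rho$ on $N$ that is positive exactly on $\Omega^\circ$ and equals the signed distance to $\partial\Omega$ near $\partial\Omega$.

\begin{lemma}\label{collar}
There are $c,\epsilon,\delta>0$ such that the following holds for all metrics $C^2$-close to $g$. If $\gamma$ is a unit speed geodesic with
$$0<\rho_0=\rho(\gamma(0))\leq\epsilon\quad\text{and}\quad p=(\rho\circ\gamma)'(0)\geq-2\sqrt{c\rho_0},$$
then $\rho(\gamma(t))\geq ct^2$ for $0\leq t\leq\delta$.
\end{lemma}

\begin{proof}
By strict concavity there are $c,C>0$ with $(\rho\circ\gamma)''(0)\geq 8c-2C|p|$ whenever $\epsilon$ is small. After increasing $C$, Taylor's formula gives
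$$\rho(\gamma(t))\geq\rho_0+pt+(4c-C|p|)t^2-Ct^3.$$
Take $C\delta\leq\min(1,c)$ and $2C\sqrt{c\epsilon}\leq c$. If $p\geq0$, then $pt\geq Cpt^2$ and we are done. If $p<0$, then $C|p|\leq c$ and $\rho_0+pt\geq-p^2t^2/4\rho_0\geq-ct^2$.
\end{proof}

Let $\Omega_0=\{\rho\geq\min(\epsilon/2,c\delta^2)\}$, a compact subset of $\Omega^\circ$. If $\partial\Omega=\emptyset$, let $\Omega_0=\Omega$. Applying the lemma to a geodesic or to its reverse, we see that every maximal geodesic of $\Omega^\circ$ meets $\Omega_0$.

\begin{lemma}\label{open}
The domain $\Omega$ is focusing for every metric $C^2$-close to $g$.
\end{lemma}

\begin{proof}
Strict concavity is an open condition. Each unit vector over $\Omega_0$ is tangent to a compact geodesic segment in $\Omega^\circ$ with a pair of conjugate points in its interior. This property survives small changes of the vector and $C^2$-small changes of the metric, so it holds for all vectors over $\Omega_0$ in one neighborhood of $g$. By Lemma \ref{collar}, every maximal geodesic of $\Omega^\circ$ for a nearby metric still meets $\Omega_0$.
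\end{proof}

We use the standard frame $X,H,V$ on $\Sigma$ (see \cite{PSU}), where $V$ generates the rotation of the fibers. If $K$ is the Gauss curvature, then
$$[V,X]=H,\qquad [V,H]=-X,\qquad [X,H]=KV.$$
We give $\Sigma$ the metric that makes this frame orthonormal. It is invariant under the rotations, and in particular under $\iota$.

The geodesic flow $\Phi_t$ carries a covector $\zeta\in T_v^*\Sigma$ to $\zeta_t=\zeta\circ d\Phi_{-t}$. The focusing condition will be used in the following form.

\begin{lemma}\label{sign}
Let $v$ lie over $\Omega^\circ$, and let $\zeta\in T^*_v\Sigma$ not be a multiple of $\alpha$. Then $\zeta_t(V)$ takes both signs on the maximal time interval about $0$ during which $\Phi_tv$ lies over $\Omega^\circ$.
\end{lemma}

\begin{proof}
Let $j(t)=\zeta_t(V)$. The bracket relations give $j'=-\zeta_t(H)$ and $j''+Kj=0$. Since $\ker\alpha$ is spanned by $V$ and $H$, the solution $j$ is not identically zero. By Sturm's theorem it has a zero in the closed interval between any two conjugate points, and this zero is simple.
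\end{proof}

A complex function $y$ on $\Sigma$ has a Fourier expansion $y=\sum y_k$ with $Vy_k=iky_k$. We call $y_k$ the part of weight $k$. Functions of weight $0$ are functions on $N$. We call $y$ even or odd if $y\circ\iota=y$ or $y\circ\iota=-y$, that is, if only even or only odd weights occur. As in \cite{GK}, $X=\eta_++\eta_-$, where $\eta_\pm$ changes weights by $\pm1$. Let $\Pi y=\sum_{k\geq1}y_k$. Comparing terms gives
\begin{equation}\label{szego}
\Pi Xy=X\Pi y-\eta_-y_1+\eta_+y_0.
\end{equation}
Note that the second term on the right is a function on $N$ and the third is odd.

The map $v\mapsto e^{-\varphi}v$ identifies $\Sigma$ with the unit tangent bundle of $e^{2\varphi}g$. It commutes with the rotations and pulls the Liouville form back to $e^\varphi\alpha$. Let $X_\varphi$ be the Reeb field of $e^\varphi\alpha$, and $\Phi^\varphi_t$ its flow. Then (\ref{szego}) holds for $X_\varphi$, with its own $\eta_\pm$ and with the same $\Pi$.

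\section{The linear problem}\label{linearcase}

Let $\Fu$ be the space of real functions on $N$ supported in $\Omega$. Let $\Ev$ and $\Od$ be the spaces of real even and odd functions on $\Sigma$ supported in $\pi^{-1}(\Omega)$. We use the language of Hamilton \cite{Ha}. These spaces are tame Fr\'echet spaces, as are the similar spaces of vector fields and forms \cite[II.1.3]{Ha}. Compositions, inverses of diffeomorphisms and flows of vector fields are smooth tame operations.

\begin{prop}\label{inverse}
There are a neighborhood $\mathcal U$ of $0$ in $\Fu$, a compact set $\omega\subset\Omega^\circ$, and a smooth tame map $\mathcal U\times\Ev\to\Od\times\Fu$, $(\varphi,h)\mapsto(u,f)$, linear in $h$, such that
$$X_\varphi u+f=h\quad\text{and}\quad\supp f\subset\omega.$$
\end{prop}

We first solve the equation up to an error that is one derivative smoother than $h$. Write $\|\cdot\|_s$ for the norm of $H^s(\Sigma)$ and $|\cdot|_s$ for the $C^s$ norm. Consider a family of linear operators $T_\varphi$. We call it \emph{bounded} if there are an integer $r$ and a neighborhood of $0$ in $\Fu$, contained in $\{|\varphi|_r\leq1\}$, on which
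$$\|T_\varphi h\|_s\leq C_s\big(\|h\|_s+|\varphi|_{s+r}\|h\|_0\big)\qquad(s=0,1,2,\dots).$$
We call it \emph{regularizing} if the same holds with $\|T_\varphi h\|_{s+1}$ on the left. Neither $r$ nor the neighborhood may depend on $s$. A composition of bounded families is bounded, and it is regularizing if one of the factors is.

The projection $\Pi$ is bounded, since it commutes with the Laplacian $\Delta\geq0$ of $\Sigma$. So is any fixed pseudodifferential operator of order $0$. So is the transport operator
$$U_th=h\circ\Phi^\varphi_{-t},$$
uniformly for $t$ in compact intervals. It satisfies
\begin{equation}\label{transport}
U_ah-U_bh=X_\varphi\int_a^bU_th\,dt.
\end{equation}
All pseudodifferential operators below are classical and independent of $\varphi$, and $\sigma$ denotes the principal symbol.

\begin{lemma}\label{disjoint}
Let $A$ and $B$ be pseudodifferential operators of order $0$. Suppose that $\zeta\mapsto\zeta_{t_0}$ carries $\supp\sigma(B)$ to a set disjoint from $\supp\sigma(A)$. Then $AU_tB$ is regularizing, uniformly for $t$ near $t_0$.
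\end{lemma}

\begin{proof}
For $(\varphi,t)$ near $(0,t_0)$ the operator $A\,(U_tBU_{-t})$ has principal symbol zero, so it has order $-1$. By the continuity of changes of variables and of composition in the symbol calculus, its norm from $H^0$ to $H^1$ is controlled by finitely many derivatives of $\Phi_t^\varphi$. Similarly, for a function $\mu$, the norm of $[A,\mu]$ from $H^0$ to $H^1$ is controlled by finitely many derivatives of $\mu$. Hence for some $r_0$, and for $(\varphi,t)$ in a fixed neighborhood of $(0,t_0)$,
\begin{equation}\label{base}
\|A\mu U_tBh\|_1\leq C|\mu|_{r_0}\|h\|_0.
\end{equation}

Now let $Z_1,Z_2,Z_3$ be the frame $X,H,V$, and write $Z_I$ for a product of $|I|$ of these fields. Since $[Z_I,A]$ has order $|I|-1$,
\begin{equation}\label{reduce}
\|Ay\|_{s+1}\leq C_s\Big(\sum_{|I|=s}\|AZ_Iy\|_1+\|y\|_s\Big).
\end{equation}
We apply this to $y=U_tBh$. We have $Z_iU_t=\sum_j\mu_{ij}U_tZ_j$, where $|\mu_{ij}|_s\leq C_s(1+|\varphi|_{s+2})$. Thus for $|I|=s$,
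$$Z_IU_tBh=\sum_{|J|=s}\mu_{IJ}U_tZ_JBh+E_I.$$
Here each $\mu_{IJ}$ is a product of $s$ of the $\mu_{ij}$, and $E_I$ collects the terms with fewer than $s$ derivatives on $Bh$. By interpolation,
$$\|E_I\|_1\leq C_s\sum_{j\leq s}(1+|\varphi|_{s+3-j})\|h\|_j\leq C_s\big(\|h\|_s+|\varphi|_{s+3}\|h\|_0\big).$$
In the remaining terms write $Z_JB=BZ_J+[Z_J,B]$. We estimate the first part by (\ref{base}), noting that $|\mu_{IJ}|_{r_0}\leq C_s$ when $|\varphi|_{r_0+2}\leq1$. The second part has order $s-1$. Both contribute at most $C_s\|h\|_s$.
\end{proof}

\begin{lemma}\label{elliptic}
Let $Q$ be a pseudodifferential operator of order $0$ with $\zeta(X)\neq0$ on $\supp\sigma(Q)$. Then for some $r$ and all $\varphi$ near $0$,
$$\|Qy\|_{s+1}\leq C_s\big(\|X_\varphi y\|_s+\|y\|_s+|\varphi|_{s+r}\|y\|_0\big)\qquad(s\geq0).$$
\end{lemma}

\begin{proof}
Ellipticity gives $\|Qy\|_1\leq C(\|XQy\|_0+\|y\|_0)$. For $\varphi$ near $0$ we may replace $X$ by $X_\varphi$, absorbing the error in the left side. The commutator $[X_\varphi,Q]$ is uniformly bounded on $H^0$, so the case $s=0$ follows. For general $s$, use (\ref{reduce}) and apply the case $s=0$ to $Z_Iy$. The commutator $[X_\varphi,Z_I]$ is a differential operator of order $s$, and it is estimated by interpolation as above.
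\end{proof}

We will also need to cut off the vertical frequency. The operator $D=-iV(1+\Delta)^{-1/2}$ is self-adjoint of order $0$. For smooth $\chi$, the operator $\chi(D)$ is pseudodifferential of order $0$, with principal symbol $\chi(\zeta(V)/|\zeta|)$ (see \cite{St}). Since $V$ and $\Delta$ commute,
\begin{equation}\label{cut}
\begin{aligned}
\Pi\chi(D)&=\Pi&&\text{if $\chi=1$ on $[0,\infty)$},\\
(1-\Pi)\chi(D)&=1-\Pi&&\text{if $\chi=1$ on $(-\infty,0]$}.
\end{aligned}
\end{equation}

\begin{lemma}\label{parametrix}
For $\varphi$ near $0$ there are smooth tame families of linear maps $h\mapsto(u,f)$ from $\Ev$ to $\Od\times\Fu$, and $S_\varphi:\Ev\to\Ev$, such that
$$X_\varphi u+f=h-S_\varphi h.$$
The family $S_\varphi$ is regularizing, and $f$ is supported in a fixed compact subset of $\Omega^\circ$.
\end{lemma}

\begin{proof}
It is enough to write
\begin{equation}\label{goal}
h=X_\varphi u+f+(\text{an odd function})+Sh
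\end{equation}
with complex $u$, $f$ and $Sh$ of arbitrary parity, supported over $\Omega$. We can then take the real part of the even part of this identity. Each operator below is built from the flow $\Phi^\varphi_t$, the field $X_\varphi$ and fixed tame linear operators, so it is smooth tame.

\medskip
\emph{Step 1: leaving the boundary.} If $\partial\Omega=\emptyset$, put $h'=h$. Otherwise choose a smooth $\theta$ on $\R$ with $\theta(s)+\theta(-s)=1$ and $\theta=0$ on $(-\infty,-1]$. Choose a smooth $\kappa$ equal to $1$ on $(-\infty,\epsilon/2]$ and to $0$ on $[\epsilon,\infty)$. Over $\Omega^\circ$ define
$$\chi_\pm=\kappa(\rho)\,\theta\big(\pm X\rho/\sqrt{c\rho}\,\big),\qquad\chi_0=1-\kappa(\rho).$$
These functions sum to $1$, and their derivatives of order $j$ are $O(\rho^{-j})$. For $h$ supported over $\Omega$, Hardy's inequality gives $\|\rho^{-j}h\|_0\leq C_j\|h\|_j$. So multiplication by $\chi_\pm$ preserves the smooth functions supported over $\Omega$, and is bounded on them in each $H^s$ norm.

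Since $X_\varphi\rho=e^{-\varphi}X\rho$, Lemma \ref{collar} shows that $U_{\pm t}(\chi_\pm h)$ is supported over $\Omega$ for $0\leq t\leq\delta$, and over $\Omega_0$ for $t=\delta$. By (\ref{transport}), $h$ differs from
$$h'=\chi_0h+U_\delta(\chi_+h)+U_{-\delta}(\chi_-h)$$
by a term $X_\varphi u$ with $u$ supported over $\Omega$. The family $h\mapsto h'$ is bounded, and $h'$ is supported over $\Omega_0$.

\medskip
\emph{Step 2: a microlocal partition.} Let $\zeta$ be a nonzero covector over $\Omega_0$ that is not a multiple of $\alpha$. Lemma \ref{sign} gives times $a$ and $b$ with
\begin{equation}\label{times}
\zeta_a(V)>0>\zeta_b(V),
\end{equation}
such that the orbit stays over $\Omega^\circ$ on an interval containing $0$, $a$ and $b$. The same times work on a conic neighborhood of $\zeta$. The multiples of $\alpha$ have the conic neighborhood $\{|\zeta(X)|>\frac34|\zeta|\}$.

By compactness we can choose pseudodifferential operators $B_0,\dots,B_p$ of order $0$ whose principal symbols sum to $1$ over a neighborhood of $\Omega_0$, with the following properties. The support of $\sigma(B_0)$ lies in $\{|\zeta(X)|>\frac34|\zeta|\}$. For $j\geq1$ there are times $a_j,b_j$ for which (\ref{times}) holds on $\supp\sigma(B_j)$. Finally, after multiplying on the left by cutoff functions, the range of $B_0$ is supported over a compact subset of $\Omega^\circ$. For $j\geq1$ the same is true of $U_tB_j$, for all $\varphi$ near $0$ and all $t$ in the smallest interval containing $0$, $a_j$ and $b_j$.

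The function $h'-\sum B_jh'$ is regularizing in $h$, and we put it into $Sh$. It remains to treat each $B_jh'$.

\medskip
\emph{Step 3: the elliptic piece.} Let $\lambda$ be a smooth function with integral $1$, supported in a short interval about $0$. Put $y=\int\lambda(t)U_tB_0h'\,dt$. By (\ref{transport}), $B_0h'-y$ has the form $X_\varphi u$ with $u$ supported over $\Omega^\circ$. Also
$$X_\varphi y=\int\lambda'(t)U_tB_0h'\,dt.$$
So both $y$ and $X_\varphi y$ are bounded in $h$. Choose $Q$ as in Lemma \ref{elliptic} with $\sigma(Q)=1$ on $\{|\zeta(X)|\geq\frac12|\zeta|\}$. That lemma shows that $Qy$ is regularizing in $h$. If the support of $\lambda$ is short enough, Lemma \ref{disjoint} with $t_0=0$ shows that $(1-Q)y$ is too. We put $y$ into $Sh$.

\medskip
\emph{Step 4: the other pieces.} Fix $j\geq1$, and write $a=a_j$, $b=b_j$ and $h_t=U_tB_jh'$. Let $y=\int_a^bh_t\,dt$, so that $h_a-h_b=X_\varphi y$. Then
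$$B_jh'=X_\varphi\int_0^ah_t\,dt+\Pi X_\varphi y+(1-\Pi)h_a+\Pi h_b.$$
By (\ref{szego}), the second term on the right is the sum of $X_\varphi\Pi y$, the function $-\eta_-y_1$ on $N$, and an odd function.

The last two terms are regularizing in $h$. Indeed, by (\ref{times}) there is $c'>0$ such that $\zeta_a(V)>c'|\zeta_a|$ on $\supp\sigma(B_j)$. Take $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[c',\infty)$. By (\ref{cut}),
$$(1-\Pi)h_a=(1-\Pi)\,\chi(D)U_aB_jh',$$
and Lemma \ref{disjoint} applies to $\chi(D)U_aB_j$. The term $\Pi h_b$ is treated in the same way.

Since $\Pi$ acts on each fiber separately, all the functions in this step are supported over a fixed compact subset of $\Omega^\circ$. Adding up the four steps gives (\ref{goal}).
\end{proof}

Let $L^2_{ev}$ be the space of real even $L^2$ functions on $\pi^{-1}(\Omega)$. The operator $S_\varphi$ extends to a compact operator on $L^2_{ev}$. So there are at most finitely many obstructions to solving (\ref{linear}). We now show that there are none.

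\begin{lemma}\label{cokernel}
Let $w$ be an even complex $L^2$ function on $\pi^{-1}(\Omega^\circ)$ with $Xw=0$ and $w_0=0$. Then $w=0$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the space of all such $w$. Its elements are orthogonal to $Xu+f$ when $u\in\Od$ and $f\in\Fu$ have compact support over $\Omega^\circ$, and by density for all $(u,f)\in\Od\times\Fu$. By Lemma \ref{parametrix} they are orthogonal to the range of $1-S_0$. Hence $\mathcal W$ is finite dimensional.

Let $w\in\mathcal W$ and $F=\Pi w$. Since $w_0=w_1=0$, (\ref{szego}) shows that $XF=0$. Thus over $\Omega^\circ$ the wave front set of $F$ lies in $\{\zeta(X)=0\}$, and it is invariant under the flow for as long as the orbit stays over $\Omega^\circ$. It also lies in $\{\zeta(V)\geq0\}$. This is because $F$, extended by zero, is annihilated by $\chi(D)$ whenever $\chi$ vanishes on $[0,\infty)$. By Lemma \ref{sign} the wave front set is empty, so $F$ is smooth over $\Omega^\circ$. Since every maximal geodesic of $\Omega^\circ$ meets $\Omega_0$, the function $F$ is bounded.

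It follows that all the powers $F,F^2,F^3,\dots$ belong to $\mathcal W$. If $F\neq0$, let $k\geq2$ be the lowest weight occurring in $F$. The lowest weight in $F^n$ is then $nk$, with part $(F_k)^n\neq0$. So the powers are linearly independent, which is impossible. Hence $\Pi w=0$. The same argument gives $\Pi\bar w=0$, and so $w=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inverse}]
The operator $1-S_0$ on $L^2_{ev}$ is Fredholm of index $0$. Let $e_1,\dots,e_n$ be an orthonormal basis of its kernel. By Lemma \ref{cokernel}, the functions $Xu+f$ with $(u,f)\in\Od\times\Fu$ compactly supported over $\Omega^\circ$ are dense in $L^2_{ev}$. So we can choose $n$ such pairs $(u_i,f_i)$ for which the $Xu_i+f_i$ span a complement to the range of $1-S_0$.

Add $\sum\langle h,e_i\rangle(u_i,f_i)$ to the pair $(u,f)$ of Lemma \ref{parametrix}, and change $S_\varphi$ accordingly. All the conclusions of that lemma remain true, and now $1-S_0$ is invertible on $L^2_{ev}$.

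We claim that $\|h\|_0\leq C\|(1-S_\varphi)h\|_0$ for all $\varphi$ near $0$. If not, there are $\varphi_i\to0$ and unit vectors $h_i$ with $(1-S_{\varphi_i})h_i\to0$. The functions $S_{\varphi_i}h_i$ are bounded in $H^1$, so a subsequence of the $h_i$ converges in $L^2$ to a unit vector $h$. The $S_{\varphi_i}$ are uniformly bounded on $L^2_{ev}$ and converge to $S_0$ on smooth functions. Hence $(1-S_0)h=0$, a contradiction.

Thus $1-S_\varphi$, which has index $0$, is invertible on $L^2_{ev}$ for $\varphi$ near $0$. Suppose $(1-S_\varphi)h=e$ with $e\in\Ev$. Then $h=e+S_\varphi h$, so $h$ is smooth, and
$$\|h\|_{s+1}\leq\|e\|_{s+1}+C_s\big(\|h\|_s+|\varphi|_{s+r}\|e\|_0\big).$$
By induction on $s$, the family $(1-S_\varphi)^{-1}$ is bounded. It is continuous in $(\varphi,e)$, by the identity
$$(1-S_\varphi)^{-1}-(1-S_{\varphi'})^{-1}=(1-S_\varphi)^{-1}(S_\varphi-S_{\varphi'})(1-S_{\varphi'})^{-1}.$$
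A continuous tame family of inverses of a smooth tame family is smooth tame \cite[I.5.3.1 and II.3.1.1]{Ha}. Composing the map of Lemma \ref{parametrix} with $(1-S_\varphi)^{-1}$ proves the proposition.
\end{proof}

\section{The nonlinear problem}\label{nonlinearcase}

We use the Nash--Moser theorem in the following form \cite[III.1.1.3]{Ha}. Let $P$ be a smooth tame map between tame Fr\'echet spaces, defined near $0$, with $P(0)=0$. Suppose that near $0$ the derivative $DP$ has a smooth tame family of right inverses. Then $P$ has a smooth right inverse, defined near $0$ and taking $0$ to $0$.

Let $\mathcal V$ be the space of $\iota$-invariant vector fields on $\Sigma$ supported over $\Omega$. Let $\mathcal A$ be the space of $1$-forms $\gamma$ supported over $\Omega$ with $\iota^*\gamma=-\gamma$. For small $Y\in\mathcal V$ let $\psi_Y(v)=\exp_v(Y(v))$, using the exponential map of the metric on $\Sigma$. This is a diffeomorphism that commutes with $\iota$ and is the identity outside $\pi^{-1}(\Omega^\circ)$. Define the smooth tame map
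$$P(Y,\varphi)=\psi_Y^*(e^\varphi\alpha)-\alpha$$
from a neighborhood of $0$ in $\mathcal V\times\Fu$ to $\mathcal A$.

\begin{proof}[Proof of Theorem \ref{realize}]
We need only produce a smooth tame family of right inverses for $DP$. Write $\alpha_\varphi=e^\varphi\alpha$. Then
$$DP(Y,\varphi)(\dot Y,f)=\psi_Y^*\big(\mathcal L_Z\alpha_\varphi+f\alpha_\varphi\big),\qquad Z=\Big(\frac d{d\epsilon}\Big|_{\epsilon=0}\psi_{Y+\epsilon\dot Y}\Big)\circ\psi_Y^{-1}.$$
The correspondence $\dot Y\leftrightarrow Z$ is a family of isomorphisms of $\mathcal V$ that is smooth tame in both directions. The same is true of $\psi_Y^*$ on $\mathcal A$. So it suffices to solve
\begin{equation}\label{forms}
\mathcal L_Z\alpha_\varphi+f\alpha_\varphi=\gamma
\end{equation}
for $\gamma\in\mathcal A$.

Since $\iota_*X_\varphi=-X_\varphi$, the function $h=\gamma(X_\varphi)$ lies in $\Ev$. Let $(u,f)$ be given by Proposition \ref{inverse}. The form $\gamma-du-f\alpha_\varphi$ vanishes on $X_\varphi$. Hence it equals $d\alpha_\varphi(Z',\cdot)$ for a unique vector field $Z'$ in $\ker\alpha$. By Cartan's formula, $Z=uX_\varphi+Z'$ solves (\ref{forms}). Since $u$ is odd, $Z$ is $\iota$-invariant, and it is supported over $\Omega$. Every step is smooth tame.
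\end{proof}

To obtain deformations we need the fibers of $P$. Let
$$\mathcal K=\{f\in\Fu:\ Xu+f=0\text{ for some }u\in\Od\}.$$

\begin{prop}\label{families}
Suppose $\dim\mathcal K\geq m$. Then there are a continuous linear map $\ell:\Fu\to\R^m$ and a smooth family $(Y_\tau,\varphi_\tau)$, defined for $\tau$ near $0$ in $\R^m$ and vanishing at $\tau=0$, such that
$$\psi_{Y_\tau}^*(e^{\varphi_\tau}\alpha)=\alpha\quad\text{and}\quad\ell(\varphi_\tau)=\tau.$$
\end{prop}

\begin{proof}
Choose independent $f_1,\dots,f_m\in\mathcal K$, and choose $\ell$ taking them to the standard basis of $\R^m$. We regard $\ell$ as a map on $\mathcal V\times\Fu$ that ignores the first factor. The construction used for (\ref{forms}), with $\gamma=0$, gives vectors $z_i=(Z_i,f_i)$ in $\ker DP(0)$.

Let $R(x)$ be the right inverse of $DP(x)$ found above, and put
$$z_i(x)=z_i-R(x)DP(x)z_i\in\ker DP(x).$$
For $x$ near $0$ the matrix $A(x)$ with columns $\ell(z_i(x))$ is invertible, since $A(0)$ is the identity. Then
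$$(\gamma,\tau)\mapsto R(x)\gamma+\sum_i\big[A(x)^{-1}\big(\tau-\ell(R(x)\gamma)\big)\big]_i\,z_i(x)$$
is a smooth tame family of right inverses for the derivative of $(P,\ell)$. The Nash--Moser theorem gives a local right inverse of $(P,\ell)$, which we evaluate at $(0,\tau)$.
\end{proof}

\section{Deformations}\label{deformations}

\begin{lemma}\label{kernel}
For every focusing domain, $\mathcal K$ is infinite dimensional.
\end{lemma}

\begin{proof}
Suppose first that $\partial\Omega\neq\emptyset$. Then $\Omega^\circ\setminus\omega$ is a nonempty open set. Let $h$ be any function on $N$ with compact support in it, and solve $Xu+f=h$ by Proposition \ref{inverse}. Then $f-h\in\mathcal K$. Since $f$ is supported in $\omega$, the map $h\mapsto f-h$ is injective.

Now suppose that $\Omega$ is closed. It is then a sphere, since a closed surface with infinite fundamental group has a geodesic that minimizes in the universal cover and so has no conjugate points. For $k\geq1$, the kernel of $\eta_-$ in weight $k$ is the space of holomorphic $k$-differentials, which is zero on the sphere. The kernel of $\eta_+$ in weight $k$ is conjugate to the space of holomorphic sections of the $k$-th power of the tangent bundle, which has dimension $2k+1$ (see \cite{GK,PSU}). The operator $\eta_+$ is elliptic with adjoint $-\eta_-$, so it maps weight $k$ onto weight $k+1$.

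For each odd $n\geq1$ choose $u_n\neq0$ of weight $n$ with $\eta_+u_n=0$. Then solve
$$\eta_+u_{k-2}=-\eta_-u_k\qquad\text{for }k=n,\,n-2,\,\dots,\,3.$$
The odd function $u^{(n)}=u_1+u_3+\dots+u_n$ satisfies $Xu^{(n)}=\eta_-u_1$. This is a complex function on the sphere, which we call $f^{(n)}$. Its real and imaginary parts lie in $\mathcal K$.

It remains to see that the $f^{(n)}$ are independent. If $\sum c_nf^{(n)}=0$, then $u=\sum c_nu^{(n)}$ satisfies $Xu=0$ and has only positive weights. Its part of lowest weight is therefore killed by $\eta_-$, so $u=0$. The $u^{(n)}$ have distinct highest weights, and so all the $c_n$ vanish.
\end{proof}

We now return to the original surface $M$. Lemma \ref{kernel} and Proposition \ref{families} give, for every $m$, a family $g_\tau=e^{2\varphi_\tau}g$ with $\varphi_\tau$ supported in $\Omega$. The diffeomorphism $\psi_{Y_\tau}$, extended by the identity to $SM$, takes $\alpha$ to the Liouville form of $g_\tau$. It therefore conjugates the geodesic flow of $g$ to that of $g_\tau$.

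\begin{proof}[Proof of Theorem \ref{lens}]
The conjugacy preserves time and is the identity over a neighborhood of $\partial M$. So $g_\tau$ and $g$ have the same lens data, and in particular the same trapped inward vectors.

An isometry from $g_\tau$ to $g_{\tau'}$ fixing $\partial M$ is a conformal automorphism of $(M,g)$ that fixes the boundary. By Schwarz reflection and unique continuation it is the identity. Then $\varphi_\tau=\varphi_{\tau'}$, and applying $\ell$ gives $\tau=\tau'$.

For the second statement, fix a conformal class and an isothermal coordinate $z$ in the interior of $M$ whose range contains $\Omega=\{|z|\leq2\}$. Choose a metric in the class that equals $4|dz|^2/(1+|z|^2)^2$ near $\Omega$. By choosing the normal derivative of the conformal factor along $\partial M$, we can also make the boundary strictly convex. The domain $\Omega$ is the unit sphere with a cap of radius less than $\pi/2$ removed. Its boundary is strictly concave, and every maximal geodesic of $\Omega^\circ$ is longer than $\pi$. Hence $\Omega$ is focusing, and by Lemma \ref{open} it remains so for all $C^2$-nearby metrics.
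\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
A sphere of positive curvature is focusing by Sturm comparison. The flows of the $g_\tau$ are conjugate, so only the count of isometry classes remains. Let $G$ be the group of conformal automorphisms of $(M,g)$. It is a Lie group of dimension at most $6$ with finitely many components. Extend $\ell$ to a continuous linear map on $C^\infty(M)$.

Fix $\tau$, and for $\sigma\in G$ write $\sigma^*g_\tau=e^{2\varphi^\sigma}g$. If $g_{\tau'}$ is isometric to $g_\tau$, then $\varphi_{\tau'}=\varphi^\sigma$ for some $\sigma\in G$, and so $\tau'=\ell(\varphi^\sigma)$. Thus all such $\tau'$ lie in the image of a smooth map from $G$ to $\R^m$.
\end{proof}

\section{Positive curvature}\label{positive}

In this section we apply Theorem \ref{realize} with $\Omega=M=S^2$.

\begin{proof}[Proof of Corollary \ref{entropy}]
Berger and Turaev \cite{BT} proved that the identity of the closed disc is a $C^\infty$ limit of area preserving diffeomorphisms with positive metric entropy. Extend the generating function of such a map to a larger disc $D$ and cut it off. We obtain compactly supported area preserving diffeomorphisms $F$ of $D$ that have positive metric entropy and are arbitrarily $C^\infty$-close to the identity. Scaling the generating function shows that $F$ is the time $2\pi$ map of a compactly supported, $C^\infty$-small Hamiltonian $H(t,z)$, which we may take to vanish for $t$ near $0$ and $2\pi$.

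Let $g$ be the round metric. Its geodesic flow is a free circle action, and no orbit is preserved by $\iota$. So an orbit has an invariant neighborhood $T=D\times\R/2\pi\Z$ that is disjoint from $\iota(T)$. On it $\alpha=dt+\lambda$, where $d\lambda$ is an area form on $D$. After a change of coordinates we may take $d\lambda$ to be a constant multiple of the standard form.

Define $\beta=\alpha+H\,dt$ on $T$. Extend it to $\iota(T)$ so that $\iota^*\beta=-\beta$, and put $\beta=\alpha$ elsewhere. On $T$ the kernel of $d\beta=d\lambda+dH\wedge dt$ is spanned by $\partial_t+W$, where $W$ is the Hamiltonian vector field defined by $d\lambda(W,\cdot)=d_zH$. Hence the Reeb flow of $\beta$ preserves $T$, and its return map to $D\times\{0\}$ is $F$, with bounded return time. The invariant volume $\beta\wedge d\beta$ induces the area $d\lambda$ on this section. By Abramov's formula the Reeb flow has positive entropy with respect to $\beta\wedge d\beta$.

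By Theorem \ref{realize}, $\beta=\psi^*(e^\varphi\alpha)$, with $\varphi$ as small as we like. The map $\psi$ conjugates the Reeb flow of $\beta$ to the geodesic flow of $e^{2\varphi}g$, and it takes $\beta\wedge d\beta$ to the Liouville measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closing}]
We use the following form of Irie's theorem, which is what the argument of \cite[Section 3]{Ir} proves (see also \cite{Ir2}). Let $\alpha$ be a contact form on a closed $3$-manifold, and let $h\geq0$ be a function that is not identically zero. Then for some $s\in[0,1]$ the form $(1+sh)\alpha$ has a closed Reeb orbit that meets $\supp h$.

Choose a compact set $O'\subset O$ with nonempty interior. Take $h$ to be even, $C^\infty$-small and supported in $O'\cup\iota(O')$. The resulting form $\beta=(1+sh)\alpha$ satisfies $\iota^*\beta=-\beta$, so $\iota$ takes closed orbits to closed orbits. Thus $\beta$ has a closed orbit meeting $O'$.

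Write $\beta=\psi^*(e^\varphi\alpha)$ by Theorem \ref{realize}. As $h\to0$ we have $\varphi\to0$ and $\psi\to\mathrm{id}$, so eventually $\psi(O')\subset O$. The image of the closed orbit under $\psi$ is the required closed geodesic.
\end{proof}

\end{document}
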